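# When Interactions Are Visible: Singularity of the Sine-Gordon Field up to 8π

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sine-Gordon field is a perturbation of the planar Gaussian free field that is subcritical for $\beta^2<8\pi$. We prove that it is singular with respect to the free field in the whole range $4\pi\le\beta^2<8\pi$, at arbitrary positive coupling and in finite or infinite volume. In fact, one sample on an arbitrarily small open set determines the coupling function there. We first construct the field, for all $\beta^2<8\pi$, as the sum of a free field and a Hölder function. We then prove a central limit theorem for a high-resolution statistic whose fluctuations come from the free field alone and whose centering reveals the interaction.

## 1 Introduction

A recurring question about a random field of the form
$$\varphi=Z+X,\tag{1.1}$$
where $Z$ is rough and Gaussian and $X$ is smoother, is whether one sample of the sum reveals anything about $X$. We answer this question for the two-dimensional sine-Gordon field, whose law is formally
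$$\mu_z(d\varphi)\propto\exp\Big(\int z(x)\,{:}\cos\beta\varphi(x){:}\,dx\Big)\,\mu_0(d\varphi).\tag{1.2}$$
Here $\mu_0$ is the law of the massive Gaussian free field on $\mathbb R^2$ and $z\ge0$ is the *coupling function*.

If $\beta^2<4\pi$ and $z$ has compact support, $\mu_z$ is equivalent to $\mu_0$ (Fröhlich, 1976). Beyond this range, a new divergence appears at each of the thresholds $4\pi,6\pi,20\pi/3,\dots$, which accumulate at $8\pi$. One expects $\mu_z$ and $\mu_0$ to be singular throughout. Gubinelli and Meyer (2024) proved this for $4\pi\le\beta^2<6\pi$, and Garban and Kupiainen (2025) reached $8\pi$ for a hierarchical version of the model. The general singularity criterion of Hairer, Kusuoka and Nagoji (2024) concerns polynomial interactions. We know of no proof that covers the full range for (1.2) itself.

One obstacle is that little is known about samples of the field near $8\pi$. Renormalization group methods treat all $\beta^2<8\pi$ in finite volume (Nicolò, Renn and Steinmann, 1986; for small coupling, Dimock and Hurd, 1993, 2000). The full range is also understood for the boundary model (Lacoin, Rhodes and Vargas, 2023) and, locally in time, for the dynamics (Chandra, Hairer and Shen, 2018). A decomposition as in (1.1), however, was obtained for $\beta^2<6\pi$ (Bauerschmidt and Hofstetter, 2022; Gubinelli and Meyer, 2024). We understand that Meyer has announced an extension of the latter construction to $\beta^2<48\pi/7$, and of its perturbative part to $8\pi$.

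Our strategy comes from high-frequency statistics. Chong, Delerue and Li (2021) observe, at mesh $\delta$, a semimartingale plus a rough process of index $H<\frac12$. They show that the smoother summand does not affect the fluctuations of variation functionals, which are of order $\delta^{1/2}$. It does affect their centering, through terms of order $\delta^{n(1-2H)}$. It can therefore be recovered once the first such term exceeds the fluctuations. We show that the same mechanism governs (1.2), with fluctuations of order $\delta$ and centering terms of order $\delta^{n\kappa}$, where
$$\kappa=2-\frac{\beta^2}{4\pi}.$$

Section 2 introduces the model and states the decomposition (1.1) for all $\beta^2<8\pi$. Section 3 contains the central limit theorem (CLT). In Section 4 we recover $z$ from one sample and deduce singularity, and Section 5 lists what remains open. The appendices contain the basic estimates (Appendix A) and the proofs of the results in Sections 2, 3 and 4 (Appendices B, C and D).

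## 2 Model

For $t\in\mathbb R$, let $r_t=e^{-t}$ and let $q_t$ be the convolution kernel of $\sqrt2\,r_te^{-r_t^2(1-\Delta)/2}$ on $\mathbb R^2$. Put
$$\dot C_t(x)=q_t*q_t(x)=\frac1{2\pi}\exp\Big(-r_t^2-\frac{|x|^2}{4r_t^2}\Big),\qquad C_t=\int_{-\infty}^t\dot C_s\,ds,\qquad C_{t,s}=C_s-C_t.\tag{2.1}$$
Then $C=C_\infty$ is the kernel of $(1-\Delta)^{-1}$, the covariance of $\mu_0$. Other masses reduce to this one by scaling. For measures $\nu,\nu'$ we write $\psi(\nu)=\int\psi\,d\nu$ and $C(\nu,\nu')=\iint C(x-y)\,\nu(dx)\nu'(dy)$.

Let $W$ be a cylindrical Brownian motion on $L^2(\mathbb R^2)$ under $\mathbb P_0$. Let $(\mathcal F_t)_{t\in\mathbb R}$ be the filtration of its increments, and set $\varphi_t=\int_{-\infty}^tq_s*dW_s$. This is a smooth Gaussian field with covariance $C_t$.

**Assumption (SG).** *We have $\beta>0$ and $\beta^2<8\pi$, so that $0<\kappa<2$. The function $z:\mathbb R^2\to[0,\infty)$ is bounded and measurable.*

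For compactly supported $z$ and $T\ge0$, define
$$I_T(\psi)=\lambda_T\int z(x)\cos\beta\psi(x)\,dx,\qquad \lambda_T=e^{\beta^2C_T(0)/2},\qquad d\mathbb P_{z,T}=\frac{e^{I_T(\varphi_T)}}{\mathbb E_0e^{I_T(\varphi_T)}}\,d\mathbb P_0.\tag{2.2}$$
By (2.1), $\lambda_T\asymp r_T^{\kappa-2}$. Let $\mu_{z,T}$ be the law of $\varphi_T$ under $\mathbb P_{z,T}$. Convergence of laws on $\mathcal S'(\mathbb R^2)$ means convergence of characteristic functionals.

**Theorem 2.1.** *Suppose that Assumption (SG) holds.*

*(i) If $z$ has compact support, $\mu_{z,T}$ converges as $T\to\infty$ to a probability measure $\mu_z$.*

*(ii) For general $z$, the limit $\mu_z=\lim_{L\to\infty}\mu_{z\mathbf 1_{B(0,L)}}$ exists.*

*(iii) The measure $\mu_z$ is the law of a sum $Z+X$, where $Z$ has law $\mu_0$ and $\mathbb E\|X\|_{C^\alpha(B)}^p<\infty$ for all $0<\alpha<\kappa$, all $p\ge1$ and all balls $B$.*

The proof is given in Appendix B. The summands $Z$ and $X$ are dependent, and the gap in regularity between them is $\kappa$. The following classical result, which our proofs do not use, shows that $z$ cannot be recovered if the gap exceeds $1$.

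**Proposition 2.2** (Fröhlich, 1976). *If $\beta^2<4\pi$ and $z$ has compact support, then $\mu_z$ and $\mu_0$ are equivalent.*

## 3 Central limit theorem for the empirical cosine

**Assumption (CLT).** *Assumption (SG) holds with $\beta^2\ge4\pi$, that is, with $\kappa\le1$. The function $\theta$ is a smooth even probability density supported in the unit ball. The function $\chi$ is continuous, compactly supported and not identically zero.*

For a resolution $\delta\in(0,\frac12)$, let $\theta_x=\delta^{-2}\theta((\cdot-x)/\delta)$. Our counterpart of a variation functional is the *empirical cosine*
$$S_\delta=\int\chi(x)\cos\big(\beta\varphi(\theta_x)\big)\,dx.\tag{3.1}$$
Let $v_\delta^2$ be its variance under $\mu_0$, and define
$$k_\delta(y)=e^{-\beta^2C(\theta_0,\theta_0)/2}\Big(\cosh\big(\beta^2\,C*\theta_0(y)\big)-1\Big),\qquad a_\delta=\int k_\delta(y)\,dy.\tag{3.2}$$
By Lemma C.1, as $\delta\to0$,
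$$a_\delta\asymp\delta^\kappa,\quad v_\delta\asymp\delta\quad(\kappa<1),\qquad\qquad a_\delta\asymp\delta\log\tfrac1\delta,\quad v_\delta\asymp\delta\sqrt{\log\tfrac1\delta}\quad(\kappa=1).\tag{3.3}$$

**Theorem 3.1.** *Suppose that Assumption (CLT) holds, and put $N(\beta)=\lfloor1/\kappa\rfloor$. There are deterministic numbers $m_1(\delta),\dots,m_{N(\beta)}(\delta)$ such that, for every $w\ge0$, under $\mu_{wz}$,*
$$\frac1{v_\delta}\Big\{S_\delta-\sum_{n=1}^{N(\beta)}w^nm_n(\delta)\Big\}\xrightarrow{\ d\ }\mathcal N(0,1)\qquad(\delta\to0),\tag{3.4}$$
*and the left-hand side stays bounded in $L^2$. The first coefficient is*
$$m_1(\delta)=\iint\chi(x)\,k_\delta(y-x)\,z(y)\,dx\,dy.$$
*Moreover, $m_n(\delta)=0$ for even $n$, and $m_n(\delta)=O(\delta^{n\kappa})$ for $n\ge3$.*

**Remark 3.2.** The statement parallels Theorem 3.1 of Chong, Delerue and Li (2021). Their identifiability threshold $H=\frac14$ corresponds to $\beta^2=4\pi$. Their limit $H\uparrow\frac12$, in which the number of centering terms diverges, corresponds to $\beta^2\uparrow8\pi$.

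**Remark 3.3.** Testing a field against a regularized version of its own interaction is a known route to singularity; see Barashkov and Gubinelli (2021), Gubinelli and Meyer (2024) and Hairer, Kusuoka and Nagoji (2024).

Theorem 3.1 is proved in Appendix C. It shares two difficulties with Theorem 2.1:

(i) The drift that generates $X$ has to be expanded to order $\lfloor2/\kappa\rfloor$ in $z$, and this order is unbounded near $8\pi$.

(ii) Our bounds on the terms of this expansion grow polynomially in $\nabla\varphi$, so large fields have to be controlled separately.

For (i), we expand the Polchinski equation as Brydges and Kennedy (1987) do. We estimate the terms with a finite-order version of the charged and neutral contraction bounds of Dimock and Hurd (2000). The remainder solves a backward equation of the type used by Gubinelli and Meyer (2024).

For (ii), we apply the Gaussian domination inequality of Fröhlich and Park (1978) to each scale of the field. It shows in advance that large fields are rare under the *interacting* measure. This observation closes the backward equation for all $\beta^2<8\pi$ and all couplings.

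## 4 Recovering the coupling function

### 4.1 Consistency and singularity

Since $v_\delta=o(a_\delta)$, the first centering term in (3.4) dominates the fluctuations. This yields our main result.

**Theorem 4.1.** *Suppose that Assumption (CLT) holds.*

*(i) Under $\mu_z$,*
$$\frac{S_\delta}{a_\delta}\longrightarrow\int\chi(x)z(x)\,dx$$
*in $L^2$ as $\delta\to0$, and almost surely along $\delta_k=e^{-k^2}$.*

*(ii) Let $U\subset\mathbb R^2$ be open, and let $z'$ be another coupling function as in Assumption (SG). Unless $z=z'$ almost everywhere on $U$, the laws of $\varphi|_U$ under $\mu_z$ and $\mu_{z'}$ are mutually singular.*

*In particular, for all $4\pi\le\beta^2<8\pi$ and every constant $z>0$, the sine-Gordon field is singular with respect to the free field on every nonempty open set.*

### 4.2 An asymptotically normal estimator

Taking the higher-order terms into account leads to a method of moments estimator of the coupling strength.

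**Corollary 4.2.** *Suppose in addition that $\int\chi z\ne0$. Let $\hat w_\delta$ be the real solution $u$ of $\sum_nu^nm_n(\delta)=S_\delta$ that is closest to $S_\delta/m_1(\delta)$. Then, under $\mu_{wz}$,*
$$\frac{m_1(\delta)}{v_\delta}\,(\hat w_\delta-w)\xrightarrow{\ d\ }\mathcal N(0,1).$$

The error is thus of order $\delta^{\beta^2/4\pi-1}$ if $\beta^2>4\pi$, and of order $(\log\frac1\delta)^{-1/2}$ if $\beta^2=4\pi$. Both results are proved in Appendix D.

## 5 Conclusion and future directions

Throughout the subcritical range, the sine-Gordon field is a free field plus a Hölder function. For $\beta^2\ge4\pi$, one sample determines its coupling function.

Our proofs need $z\ge0$ and use the heat kernel regularization (2.1). We do not treat couplings that change sign, the massless model or lattice regularizations. We also do not show that the rate in Corollary 4.2 is optimal.

## Appendix A. Basic estimates

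In this appendix, $z$ has compact support, $\mathbb P=\mathbb P_{z,T}$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb P)$. We write $\|\cdot\|_B$ for the supremum norm on a ball $B$.

Constants in $\lesssim$ may depend on $\beta$, $\theta$, $\chi$, an upper bound for $z$, and exponents such as $p$. Unless stated otherwise, they do not depend on $T$, $\delta$, the support of $z$, or any points and times.

### A.1 Size estimates

**Lemma A.1** (Gaussian domination). *If $\xi$ belongs to the first Wiener chaos of $W$, then $\mathbb Ee^\xi\le\exp(\frac12\mathbb E_0\xi^2)$. Hence $\|\xi\|_p\lesssim(\mathbb E_0\xi^2)^{1/2}$ for all $p$.*

*Proof.* Let $h(x)=\mathbb E_0[\xi\varphi_T(x)]$. The Cameron–Martin formula gives
$$\mathbb E_0e^{\xi+I_T(\varphi_T)}=e^{\mathbb E_0\xi^2/2}\,\mathbb E_0e^{I_T(\varphi_T+h)}.$$
The last expectation equals
$$\sum_{n\ge0}\frac{(\lambda_T/2)^n}{n!}\sum_{\sigma\in\{\pm1\}^n}\int e^{i\beta\sum_j\sigma_jh(x_j)}\,\mathbb E_0\big[e^{i\beta\sum_j\sigma_j\varphi_T(x_j)}\big]\prod_jz(x_j)\,dx_j.$$
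All factors other than the phase are nonnegative, so the sum is largest at $h=0$. ∎

Let $t\ge0$. Under $\mathbb P_0$, the field $r_s\nabla\varphi_s(y)$ on $[t,t+1]\times B(x,r_t)$ has bounded variance. Its increments have standard deviation $\lesssim|s-s'|^{1/2}+|y-y'|/r_t$. Lemma A.1 and Kolmogorov's criterion therefore give
$$\Big\|\sup_{t\le s\le t+1}r_s\|\nabla\varphi_s\|_{B(x,r_t)}\Big\|_p\lesssim1.\tag{A.1}$$

The maximum of $J$ variables with bounded moments of all orders has $L^p$-norm $\lesssim J^{\eta/2}$ for every $\eta>0$. Covering a large ball by small ones, we obtain
$$\big\|\,r_t\|\nabla\varphi_t\|_{B(x,L)}\big\|_p\lesssim(L/r_t)^\eta,\qquad L\ge r_t.\tag{A.2}$$
Both bounds also hold under $\mathbb P_0$ with $\varphi_\cdot-\varphi_{t_0}$ in place of $\varphi_\cdot$, for any $t_0\le t$.

Write $DG[f]$ for the derivative of a functional $G$ in the direction $f$. For $t\le T$, define
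$$F_t[f]=\mathbb E\big[DI_T(\varphi_T)[f]\,\big|\,\mathcal F_t\big],\qquad g_{t,y}=r_tq_t(\cdot-y),\qquad u_t(y)=r_t^{-1}F_t[g_{t,y}].$$
For each bounded $f$, the process $F_t[f]$ is a bounded $\mathbb P$-martingale. By the Clark–Ocone formula and Girsanov's theorem, $d\widetilde W_t=dW_t-u_t\,dt$ defines a cylindrical Brownian motion under $\mathbb P$. Thus
$$d\varphi_t=q_t*u_t\,dt+q_t*d\widetilde W_t,\qquad t\le T.\tag{A.3}$$

**Lemma A.2.** *For all $t\le T$ and all $p$, we have $\|r_tu_t(y)\|_p\lesssim1$.*

*Proof.* If $t\ge T-2$, then $|F_t[g_{t,y}]|\lesssim\lambda_T\|g_{t,y}\|_{L^1}\lesssim1$.

Let $0\le t\le T-2$. For $s\in[t+1,t+2]$, let $h_s$ be the kernel of $(r_t^2/r_s)e^{-(r_t^2-r_s^2)(1-\Delta)/2}$ centered at $y$. Then $q_s*h_s=g_{t,y}$ and $\|h_s\|_{L^2}\lesssim1$. The variable $\xi=\int_{t+1}^{t+2}\langle h_s,dW_s\rangle$ satisfies
$$\mathbb E[\xi\mid\mathcal F_t]=\int_{t+1}^{t+2}\mathbb E\big[F_s[g_{t,y}]\mid\mathcal F_t\big]\,ds=r_tu_t(y),$$
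and $\|\xi\|_p\lesssim1$ by Lemma A.1.

If $t<0$, then $g_{t,y}$ is a mixture of the functions $g_{0,y'}$ with total mass $r_t^2e^{-(r_t^2-1)/2}\lesssim1$. The martingale property reduces this case to $t=0$. ∎

### A.2 Estimates for local functionals

For functionals $G,G'$ and $t\le s$, define
$$E_{t,s}G(\psi)=\mathbb E_0G(\psi+\varphi_s-\varphi_t),\qquad b_t(G)(y)=DG[\dot C_t(\cdot-y)],$$
$$\Gamma_t(G,G')=DG[b_t(G')]=\int DG[q_t(\cdot-y)]\,DG'[q_t(\cdot-y)]\,dy.$$
Let $\mathcal L_t$ be the generator of $\varphi_t$ under $\mathbb P_0$, so that $(\partial_t+\mathcal L_t)E_{t,s}G=0$.

We call $K$ *elementary on a ball $B$, of degree $n$ and charge $Q\in\mathbb Z$*, if
$$K(\psi)=\int e^{i\beta\psi(\nu)}\,\pi(d\nu).$$
Here $\pi$ is a finite signed measure on the set of signed measures $\nu$ on $B$ with total variation at most $n$ and $\nu(B)=Q$. Such a $K$ is an entire function of the complex field $\psi\in C^1$.

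For $t\ge0$ and $\ell\ge r_t$, we write $G\in\mathcal K_t(\ell,a)$, and say that $G$ has *size* $a$, if
$$G=\sum_{|Q|\le n}\sum_{j\ge1}\int_\Lambda K_{x,j,Q}\,dx$$
for a compact set $\Lambda$, the *base*, and pieces $K_{x,j,Q}$ with the following properties. Each piece is elementary on $B=B(x,j\ell)$, of degree $n$ and charge $Q$. The pieces satisfy $K_{x,j,-Q}(\psi)=K_{x,j,Q}(-\psi)$ and, for all complex $\psi$,
$$|K_{x,j,Q}(\psi)|\le aA_j\,\omega,\qquad\omega=(1+r_t\|\nabla\psi\|_B)^\gamma\,e^{n\beta\|\operatorname{Im}\psi\|_B}.\tag{A.4}$$
The sequence $(A_j)$ decreases faster than any power of $j$. The data $n$, $\gamma$ and $(A_j)$ follow the same convention as the constants in $\lesssim$.

We record three consequences. Put $|f|_{B,t}=\|f\|_B+r_t\|\nabla f\|_B$. By Cauchy's estimate,
$$|DK_{x,j,Q}[f]|\lesssim aA_j\,\omega\,|f|_{B,t},\qquad|D^2K_{x,j,Q}[f,f']|\lesssim aA_j\,\omega\,|f|_{B,t}|f'|_{B,t}.\tag{A.5}$$
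If $f$ is one of $g_{t,y}$, $\dot C_t(\cdot-y)$ and $r_t\partial_i\dot C_t(\cdot-y)$, then for $s\ge t$ and every $M$,
$$|f|_{B(x,jr_s),s}\lesssim j^M(1+|x-y|/r_t)^{-M}.\tag{A.6}$$
Finally, at $\psi=\varphi_t$, (A.2) gives
$$\|\omega\|_p\lesssim j\vartheta,\qquad\vartheta=(\ell/r_t)^{\kappa/4}.\tag{A.7}$$

**Lemma A.3.** *Let $0\le t\le s$. In each of the following statements, the new functional has the same base $\Lambda$ as $G$.*

*(i) If $G\in\mathcal K_t(\ell,a)$ and $G'\in\mathcal K_t(r_t,a')$, then $\Gamma_t(G,G')\in\mathcal K_t(\ell,aa'r_t^2)$.*

*(ii) If $G\in\mathcal K_s(\ell,a)$ and $r_t\le\ell$, then $E_{t,s}G\in\mathcal K_t\big(\ell,a(\ell/r_s)^{\kappa/2}\big)$.*

*(iii) If $G\in\mathcal K_s(r_s,a)$, then $E_{t,s}G-c\in\mathcal K_t\big(r_t,a(r_s/r_t)^{2-\kappa}\big)$, where*
$$c=\sum_j\int_\Lambda E_{t,s}K_{x,j,0}(0)\,dx\qquad\text{satisfies}\qquad|c|\lesssim a|\Lambda|.$$

*Proof.* (i) Fix a piece $K=K_{x,j,Q}$ of $G$, indices $j',Q'$ and an integer $l\ge1$. Let $b$ be the integral of $b_t(K'_{x',j',Q'})$ over the points $x'$ in the base of $G'$ with $(l-1)\ell\le|x'-x|<l\ell$. Let $\omega'$ be the weight of $G'$ on the ball $\widehat B=B(x,(j+j'+l)\ell)$.

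The annulus has distance at least $(l-1-j)r_t$ from $B(x,j\ell)$. Hence (A.5) and (A.6) give, for $M\ge3$,
$$|b|_{B(x,j\ell),t}\lesssim a'r_t^2A'_{j'}\,(jj')^M\,l^{2-M}\,\omega'.$$
The functional $DK[b]$ is elementary on $\widehat B$, and degrees and charges add. We bound it by (A.5) and group the terms by $j+j'+l$ and $Q+Q'$. The new coefficients decrease rapidly because $M$ is arbitrary. The symmetry under $\psi\mapsto-\psi$ is preserved because the two derivatives produce two signs.

(ii) With $\zeta=\varphi_s-\varphi_t$, we have
$$1+r_s\|\nabla(\psi+\zeta)\|_B\le(1+r_t\|\nabla\psi\|_B)(1+r_s\|\nabla\zeta\|_B).$$
Now apply (A.2) to $\zeta$ with $\eta$ small.

(iii) Let $K=K_{x,j,Q}$ and $B=B(x,jr_s)\subset B(x,jr_t)$.

Suppose first that $Q\ne0$, and put $h(y)=\beta Q\,(C_{t,s}(y-x)-C_{t,s}(0))$. Then
$$E_{t,s}K(\psi)=e^{-\beta^2Q^2C_{t,s}(0)/2}\,\mathbb E_0K\big(\psi+\zeta-\zeta(x)+ih\big).$$
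To check this for $K=e^{i\beta\psi(\nu)}$, split $\nu$ into a mass $Q$ at $x$ and a remainder of total mass zero.

By (2.1), $\|h\|_B\lesssim1+\log j$ and $r_s\|\nabla h\|_B\lesssim1$. By (A.4) and (A.2), the expectation is therefore at most a constant times $aA_j\omega$ times a fixed power of $j$. The prefactor is at most $\lambda_t/\lambda_s\lesssim(r_s/r_t)^{2-\kappa}$.

Now let $Q=0$. Then $K$ is even and does not change when a constant is added to $\psi$. The function
$$\Psi(u)=\mathbb E_0K\big(\zeta+u(\psi-\psi(x))\big),\qquad u\in\mathbb C,$$
is entire and even, with $\Psi(1)=E_{t,s}K(\psi)$ and $\Psi(0)=E_{t,s}K(0)$.

Put $d=jr_s\|\nabla\psi\|_B$. For $|u|\le1/d$ we have $|\Psi(u)|\lesssim aA_jj^\gamma$, which in particular bounds $c$. We claim that
$$|\Psi(1)-\Psi(0)|\lesssim aA_jj^\gamma\,d^2\,\omega.$$
For $d\le1$ this is the Schwarz lemma, since $\Psi'(0)=0$. For $d>1$ it follows by bounding the two terms separately. Finally, $d^2=j^2(r_s/r_t)^2(r_t\|\nabla\psi\|_B)^2$. We thus gain $(r_s/r_t)^2\le(r_s/r_t)^{2-\kappa}$, at the cost of raising $\gamma$ by $2$. ∎

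### A.3 Expansion of the drift

Let $n_*=\lfloor2/\kappa\rfloor$ and $\alpha_*=(n_*+1)\kappa>2$. For $0\le t\le T$, define
$$V_t^{(1)}=E_{t,T}I_T=I_t,\qquad V_t^{(n)}=\frac12\sum_{k=1}^{n-1}\int_t^TE_{t,s}\Gamma_s\big(V_s^{(k)},V_s^{(n-k)}\big)\,ds,\qquad V_t=\sum_{n=1}^{n_*}V_t^{(n)}.$$
For fixed $T$, these are finite mixtures of functionals $e^{i\beta\psi(\nu)}$ with coefficients that are $C^1$ in $t$. Itô's formula and Fubini's theorem therefore apply to them. The same holds for the functionals in Appendix C.

By construction, $V_T=I_T$ and
$$(\partial_t+\mathcal L_t)V_t+\tfrac12\Gamma_t(V_t,V_t)=H_t:=\frac12\sum_{\substack{k,l\le n_*\\k+l>n_*}}\Gamma_t\big(V_t^{(k)},V_t^{(l)}\big).\tag{A.8}$$

Up to an additive constant in $V_t^{(n)}$, we have
$$V_t^{(n)}\in\mathcal K_t(r_t,r_t^{n\kappa-2}),\qquad H_t\in\mathcal K_t(r_t,r_t^{\alpha_*-2}),\tag{A.9}$$
with base $\operatorname{supp}z$. This is clear for $n=1$. The induction step follows from Lemma A.3 (i) and (iii), because for $n\ge2$,
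$$\int_t^Tr_s^{n\kappa-2}(r_s/r_t)^{2-\kappa}\,ds\lesssim r_t^{n\kappa-2}.$$
Part (i) of the lemma then gives the claim for $H_t$.

The error of this expansion is described by
$$\rho_t(y)=r_tu_t(y)-DV_t(\varphi_t)[g_{t,y}],\qquad R_t=q_t*u_t-b_t(V_t)(\varphi_t)=r_t^{-2}\int g_{t,y}\,\rho_t(y)\,dy.$$

**Proposition A.4.** *For $0\le t\le T$ and all $p$, we have $\|\rho_t(y)\|_p\lesssim r_t^{\alpha_*}$. Moreover,*
$$\|r_tu_t(y)\|_p\lesssim r_t^\kappa\qquad\text{for all }t\le T.\tag{A.10}$$

*Proof.* By (A.5)–(A.7) and (A.9), $\|DV_t(\varphi_t)[g_{t,y}]\|_p\lesssim r_t^\kappa$. So (A.10) follows from the first claim when $t\ge0$, and from Lemma A.2 when $t<0$. Lemma A.2 also gives the preliminary bound
$$\|\rho_t(y)\|_p\lesssim1\qquad\text{for all }p.\tag{A.11}$$

Fix $g=g_{t,y}$. Differentiating (A.8) gives
$$(\partial_s+\mathcal L_s)DV_s[g]+D^2V_s[g,b_s(V_s)]=DH_s[g].$$
We apply Itô's formula to $DV_s(\varphi_s)[g]$, using (A.3). Since $F_s[g]$ is a martingale with the same terminal value,
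$$\rho_t(y)=\mathbb E\Big[\int_t^T\Big(DH_s[g]+r_s^{-2}\int D^2V_s[g,g_{s,y'}]\,\rho_s(y')\,dy'\Big)ds\,\Big|\,\mathcal F_t\Big].\tag{A.12}$$
All functionals here are evaluated at $\varphi_s$.

By (A.5)–(A.7) and (A.9), we have $\|DH_s[g]\|_p\lesssim r_t^2r_s^{\alpha_*-2}$ and
$$\begin{aligned}\|D^2V_s[g,g_{s,y'}]\|_p&\lesssim r_s^{\kappa-2}\int\Big(1+\frac{|x-y|}{r_t}\Big)^{-3}\Big(1+\frac{|x-y'|}{r_s}\Big)^{-6}dx\\&\lesssim r_s^\kappa\Big(1+\frac{|y-y'|}{r_t}\Big)^{-3}.\end{aligned}$$
Let $Y$ be $D^2V_s[g,g_{s,y'}]$ divided by the last expression. All moments of $Y$ are bounded. Splitting according to whether $|Y|\le r_s^{-\kappa/2}$ gives
$$\|Y\rho_s(y')\|_p\le r_s^{-\kappa/2}\|\rho_s(y')\|_p+\big\|Y\mathbf 1_{\{|Y|>r_s^{-\kappa/2}\}}\big\|_{2p}\,\|\rho_s(y')\|_{2p}.$$
By Markov's inequality and (A.11), the second term is $\lesssim r_s^M$ for every $M$.

Put $x_t=r_t^{-2}\sup_y\|\rho_t(y)\|_p$, which is bounded on $[0,T]$ by (A.11). Inserting these estimates into (A.12), with $M=\alpha_*$, we find
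$$x_t\lesssim r_t^{\alpha_*-2}+\int_t^Tr_s^{\kappa/2}x_s\,ds.$$
Since $\int_0^\infty r_s^{\kappa/2}ds<\infty$, Gronwall's lemma yields $x_t\lesssim r_t^{\alpha_*-2}$. ∎

## Appendix B. Proof of Theorem 2.1

*Proof of (i).* In this part, constants may depend on $\operatorname{supp}z$. We compare $\mathbb P$ with an auxiliary drift measure, an idea taken from Barashkov and Gubinelli (2021).

Let $\mathcal N_s(\psi)=\sup_xr_s|\nabla\psi(x)|/(1+|x|)$. By (A.9), (A.5) and (A.6), there is a $\gamma$ such that for real $\psi$ and $0\le s\le T$,
$$|H_s(\psi)|\lesssim r_s^{\alpha_*-2}(1+\mathcal N_s(\psi))^\gamma,\qquad r_s\|\nabla b_s(V_s)(\psi)\|_\infty\lesssim r_s^\kappa(1+\mathcal N_s(\psi))^\gamma.\tag{B.1}$$
Fix $\eta>0$ with $\gamma\eta<\min(\kappa,\alpha_*-2)$. Below, $o(1)$ denotes a quantity that tends to $0$ as $t\to\infty$, uniformly in $T\ge t$.

By (A.1) and a union bound over the cells $[t+k,t+k+1]\times B(x,r_{t+k})$, we have for large $p$
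$$\mathbb P\big(\mathcal N_s(\varphi_s)>r_s^{-\eta}\text{ for some }s\ge t\big)\lesssim\sum_{k\ge0}r_{t+k}^{\eta p-2}=o(1).\tag{B.2}$$
The same holds under $\mathbb P_0$ for $\varphi_s-\varphi_t$. The same argument with the weight $(1+|x|)^{1/2}$ shows that $\mathcal N_s(\varphi_s)$ is continuous in $s$. Define
$$\Omega_t=\{\mathcal N_t(\varphi_t)\le r_t^{-\eta}\},\qquad\sigma=\inf\{s\ge t:\mathcal N_s(\varphi_s)\ge3r_s^{-\eta}\}.$$
By (B.2), $\mathbb P(\Omega_t\cap\{\sigma>T\})=1-o(1)$.

Under $\mathbb P_0$, Itô's formula and (A.8) give
$$e^{I_T(\varphi_T)}=e^{V_t(\varphi_t)}\exp\Big(\int_t^TH_s(\varphi_s)\,ds\Big)\,\mathcal E,$$
where $\mathcal E$ is the stochastic exponential of $\int_t^TDV_s(\varphi_s)[q_s*dW_s]$. The integrand is bounded for fixed $T$, so $\widehat{\mathbb P}=\mathcal E\cdot\mathbb P_0$ is a probability measure. Under $\widehat{\mathbb P}$,
$$\varphi_s=\varphi_t+\int_t^sb_{s'}(V_{s'})(\varphi_{s'})\,ds'+\zeta_s,$$
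where $\zeta$ is independent of $\mathcal F_t$ and has the $\mathbb P_0$-law of $\varphi_\cdot-\varphi_t$.

On $\Omega_t$ and for $s\le\sigma\wedge T$, the first summand contributes at most $r_s^{-\eta}$ to $\mathcal N_s(\varphi_s)$. The second contributes $o(1)$ by (B.1). Applying (B.2) to $\zeta$, we obtain $\widehat{\mathbb P}(\sigma>T\mid\mathcal F_t)=1-o(1)$ on $\Omega_t$. On $\{\sigma>T\}$, (B.1) also gives $\int_t^T|H_s(\varphi_s)|\,ds=o(1)$. Hence, uniformly in $A\in\mathcal F_t$,
$$\mathbb E_0\big[e^{I_T(\varphi_T)};A\cap\Omega_t\cap\{\sigma>T\}\big]=(1+o(1))\,\mathbb E_0\big[e^{V_t(\varphi_t)};A\cap\Omega_t\big].$$
Divide this by the same identity with $A$ equal to the whole space. It follows that $\mathbb P|_{\mathcal F_t}$ is within $o(1)$, in total variation, of the probability measure
$$\mathbb P^t_T\propto\mathbf 1_{\Omega_t}\,e^{V_t(\varphi_t)}\,\mathbb P_0|_{\mathcal F_t}.$$

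In the construction of the pieces in (A.9), $T$ enters only as the upper limit of integrals. By induction on $n$, dominated convergence and Cauchy's formula, each piece converges pointwise as $T\to\infty$. So $V_t(\varphi_t)$, minus a constant, converges boundedly on $\Omega_t$. Therefore $\mathbb P^t_T$ converges in total variation for each fixed large $t$.

It follows that $(\mathbb P_{z,T}|_{\mathcal F_{t_0}})_T$ is Cauchy in total variation for every $t_0$. For a Schwartz function $f$, Lemma A.1 gives
$$\|\varphi_T(f)-\varphi_{t_0}(f)\|_2^2\lesssim C_{t_0,\infty}(f,f),\qquad\|\varphi_T(f)\|_2^2\lesssim C(f,f),$$
with absolute constants. The first bound shows that the characteristic functionals converge. The second shows that their limit is continuous, so Minlos' theorem provides $\mu_z$. ∎

*Proof of (ii).* We recall the monotonicity argument of Fröhlich and Park (1978). By symmetry, the characteristic functional of $\mu_{z,T}$ is $\mathbb E\cos\varphi_T(f)$. Its derivative with respect to $z(y)$ is
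$$\lambda_T\operatorname{Cov}\big(\cos\varphi_T(f),\cos\beta\varphi_T(y)\big).$$
Write two independent $\mathbb P_0$-copies of $\varphi_T$ as $\xi\pm\xi'$, with $\xi$ and $\xi'$ independent and identically distributed. The covariance is then a positive multiple of
$$\mathbb E_0\Big[\sin\xi(f)\sin\beta\xi(y)\,\sin\xi'(f)\sin\beta\xi'(y)\,\exp\Big(2\lambda_T\int z\cos\beta\xi\,\cos\beta\xi'\Big)\Big].$$
Expanding the exponential turns this into a sum of integrals of squares, so it is nonnegative.

The characteristic functionals of $\mu_{z\mathbf 1_{B(0,L)}}$ thus increase with $L$. They are bounded and equicontinuous, and Minlos' theorem applies to their limit. ∎

*Proof of (iii).* By (A.3), $\varphi_T=Z_T+X_T$, where $Z_T$ is Gaussian with covariance $C_T$ and $X_T=\int_{-\infty}^Tq_t*u_t\,dt$. For $t\ge0$ and each integer $k\ge0$,
$$r_t^k\|\nabla^kq_t*u_t\|_{B(x,r_t)}\lesssim r_t^{-2}\int(1+|x-y|/r_t)^{-3}\,|r_tu_t(y)|\,dy.\tag{B.3}$$
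Let $B$ be a unit ball. By (A.10), covering and interpolation, $\|q_t*u_t\|_{C^\alpha(B)}$ has $L^p$-norm $\lesssim r_t^{\kappa-\alpha-\eta}$ for every $\eta>0$. For $t<0$, Lemma A.2 bounds the same norm by a constant times $e^{-r_t^2/2}$.

Hence $\|X_T\|_{C^\alpha(B)}$ has bounded moments for all $\alpha<\kappa$, uniformly in $T$ and $\operatorname{supp}z$. The pairs $(Z_T,X_T)$ are therefore tight. Any limit point, as $T\to\infty$ and then $L\to\infty$, has the required properties. ∎

## Appendix C. Proof of Theorem 3.1

### C.1 Two auxiliary lemmas

**Lemma C.1.** *The relations (3.3) hold, and $k_\delta/a_\delta$ is an approximate identity.*

*Proof.* The kernel $C$ is positive, decays exponentially, and equals $\frac1{2\pi}\log\frac1{|y|}+O(1)$ near $0$. For $|y|\le1$, both $C*\theta_0(y)$ and $C(\theta_0,\theta_y)$ therefore equal $\frac1{2\pi}\log\frac1{|y|\vee\delta}+O(1)$. Hence
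$$k_\delta(y)\asymp\delta^{2-\kappa}(|y|\vee\delta)^{2\kappa-4},\qquad|y|\le1.$$
The mass of $k_\delta$ outside any fixed ball around $0$ is $O(\delta^{2-\kappa})$. This proves the claims about $a_\delta$ and $k_\delta$.

Next,
$$v_\delta^2=\iint\chi(x)\chi(x+y)\,e^{-\beta^2C(\theta_0,\theta_0)}\big(\cosh(\beta^2C(\theta_0,\theta_y))-1\big)\,dx\,dy.$$
The kernel here obeys the same estimates as $\delta^{2-\kappa}k_\delta$. Since $\int\chi^2>0$, we obtain $v_\delta^2\asymp\delta^{2-\kappa}a_\delta$. ∎

We return to the setting of Appendix A. Let $\nu\ge0$ have mass at least $1$ and support in a ball of radius $\ell\ge r_s$. Then, for $t\le s$,
$$e^{-\beta^2C_{t,s}(\nu,\nu)/2}\lesssim\min\Big(1,\frac{\ell}{r_t\wedge1}\Big)^{2-\kappa}.\tag{C.1}$$
To see this, integrate the inequality $2\pi\dot C_u(\nu,\nu)\ge1-r_u^2-\ell^2/r_u^2$ over $\ell\le r_u\le r_t\wedge1$.

**Lemma C.2.** *Let $0\le s\le T$, $\nu_x=\theta_x\pm\theta_{x+y}$ and $\ell=\delta+r_s+|y|$. Then*
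$$\Big\|\int\chi(x)\chi(x+y)\big(e^{i\beta\varphi_s(\nu_x)}-\mathbb E_0e^{i\beta\varphi_s(\nu_x)}\big)\,dx\Big\|_2\lesssim\ell^{\kappa/2}.$$

*Proof.* Let $c_t=e^{-\beta^2C_{t,s}(\nu_0,\nu_0)/2}$ and $Y^x_t=c_te^{i\beta\varphi_t(\nu_x)}$. The difference in parentheses is $Y^x_s-Y^x_{-\infty}$, and
$$dY^x_t=i\beta Y^x_t\,\langle q_t*\nu_x,\,u_t\,dt+d\widetilde W_t\rangle.$$
Put $\epsilon_t=c_t\|q_t*\nu_0\|_{L^1}/r_t$. Then
$$\epsilon_t\lesssim\min(1,\ell/r_t)\,e^{-r_t^2/4}\le(\ell/r_t)^{\kappa/2}e^{-r_t^2/4}.$$
For the plus sign this follows from (C.1). For the minus sign it holds because $\nu_0$ has total mass zero.

By (A.10), the drift contributes $\lesssim\int\epsilon_tr_t^\kappa\,dt$. By Itô's isometry and Young's inequality, the martingale contributes $\lesssim(\int\epsilon_t^2r_t^2\,dt)^{1/2}$. Both are $\lesssim\ell^{\kappa/2}$. ∎

### C.2 Main argument

We first regard $S_\delta$ as a functional of $\varphi_T$ under $\mathbb P=\mathbb P_{z,T}$. Let $\tau=\log(1/\delta)$. We take $T\ge\tau$ so large that the $\mathbb P_0$-variance of $S_\delta(\varphi_T)$ is within $\delta^4$ of $v_\delta^2$. All error terms below are uniform in such $T$ and in $\operatorname{supp}z$. Note that $\delta^{2-\kappa}=o(v_\delta)$.

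*Step 1: Expansion of the statistic.* For $0\le t\le T$, define
$$O^{(0)}_t=E_{t,T}S_\delta,\qquad O_t^{(n)}=\sum_{k=0}^{n-1}\int_t^TE_{t,s}\Gamma_s\big(O_s^{(k)},V_s^{(n-k)}\big)\,ds,\qquad O_t=\sum_{n=0}^{n_*}O_t^{(n)}.$$
All decompositions of these functionals will have base $\operatorname{supp}\chi$.

For $t\ge\tau$, we have $O_t^{(0)}\in\mathcal K_t(\delta,1)$ and
$$O_t^{(n)}\in\mathcal K_t\big(\delta,\ \delta^{n\kappa}(r_t/\delta)^{\kappa/2}\big),\qquad n\ge1.\tag{C.2}$$
Indeed, by induction, (A.9) and Lemma A.3 (i), each $\Gamma_s$-term has size $\delta^{n\kappa}(r_s/\delta)^\kappa$. We then apply Lemma A.3 (ii) and integrate over $s$.

For $t\le\tau$, write $O_t^{(n)}$ as $E_{t,\tau}O_\tau^{(n)}$ plus the integral over $[t,\tau]$. Then, up to an additive constant,
$$O_t^{(n)}\in\mathcal K_t\big(r_t,\ (\delta/r_t)^{2-\kappa}r_t^{n\kappa}\big),\qquad n\ge0.\tag{C.3}$$
This follows by induction from Lemma A.3 (i) and (iii), since each $\Gamma_s$-term now has size $(\delta/r_s)^{2-\kappa}r_s^{n\kappa}$.

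Let $e_n$ be the additive constant at $t=0$. It is homogeneous of degree $n$ in $z$, and Lemma A.3 (iii) gives
$$|e_n|\lesssim\delta^{n\kappa}+\delta^{2-\kappa}\int_\delta^1r^{(n+1)\kappa-2}\,\frac{dr}r.$$
Thus $e_n=O(\delta^{n\kappa})$ for $2\le n\le N(\beta)$, and $e_n=o(v_\delta)$ for $n>N(\beta)$. The charges in $V^{(n)}$ have the parity of $n$, and those in $O^{(n)}$ have the parity of $n+1$. Constants arise only from charge zero, so $e_n=0$ for even $n$.

*Step 2: The first constant.* Under $\mathbb P_0$, the processes $O_t^{(0)}(\varphi_t)$ and $I_t(\varphi_t)$ are martingales. Their expected covariation on $[0,T]$ is $\mathbb E_0O_0^{(1)}(\varphi_0)$, which equals $e_1+O(\delta^{2-\kappa})$ by (C.3). Their covariance at time $t$ is
$$e^{-\beta^2C_T(\theta_0,\theta_0)/2}\iint\chi(x)z(y)\big(\cosh(\beta^2C_t*\theta_0(y-x))-1\big)\,dx\,dy.\tag{C.4}$$
At $t=0$ this is $O(\delta^{2-\kappa})$, because $C_0$ is bounded and integrable. Hence $e_1$ equals (C.4) at $t=T$, up to an error $O(\delta^{2-\kappa})$.

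*Step 3: Reduction to one martingale.* Let $G\in\mathcal K_t(\ell,a)$ have base $\operatorname{supp}\chi$, and let $\vartheta$ be as in (A.7). Evaluating at $\varphi_t$, we claim that
$$\|G\|_2\lesssim a\vartheta,\qquad\|DG[R_t]\|_2\lesssim a\vartheta^2r_t^{\alpha_*},\qquad\|\Gamma_t(G,G)^{1/2}\|_2\lesssim a\ell\vartheta.\tag{C.5}$$
The first bound follows from (A.7). For the second, Proposition A.4 and the argument of (B.3), together with covering, show that $|R_t|_{B(x,j\ell),t}$ has $L^p$-norm $\lesssim j\vartheta r_t^{\alpha_*}$. We then use (A.5).

For the third bound, note that $\Gamma_t(G,G)^{1/2}$ is the supremum of $DG[q_t*h]$ over $\|h\|_{L^2}=1$. By the Cauchy–Schwarz inequality,
$$|q_t*h|^2_{B(x,j\ell),t}\lesssim j^3\int h(y)^2(1+|x-y|/\ell)^{-3}\,dy.$$
The integral of the right-hand side over $x$ is $\lesssim j^3\ell^2$. Now (A.5), the Cauchy–Schwarz inequality in $x$ and (A.7) prove the claim.

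By Itô's formula and (A.3),
$$\begin{aligned}S_\delta=O_0(\varphi_0)&+\int_0^T\Big(\sum_{\substack{k,l\le n_*\\k+l>n_*}}\Gamma_t\big(O_t^{(k)},V_t^{(l)}\big)+DO_t[R_t]\Big)dt\\&+\sum_{n=0}^{n_*}\int_0^TDO_t^{(n)}[q_t*d\widetilde W_t].\end{aligned}$$
We estimate these terms in $L^2$ using (C.2), (C.3) and (C.5).

- The initial term is $\sum_ne_n+O(\delta^{2-\kappa})$.
- The $dt$-integrand is $\lesssim\delta^{\alpha_*}(r_t/\delta)^{\kappa/2}$ for $t\ge\tau$, and $\lesssim(\delta/r_t)^{2-\kappa}r_t^{\alpha_*}$ for $t\le\tau$. Its integral is $O(\delta^{2-\kappa})$.
- Each stochastic integral with $n\ge1$ has second moment
$$\lesssim\delta^{2+2\kappa}+\delta^{4-2\kappa}\int_\delta^1r^{4\kappa-2}\,\frac{dr}r=o(v_\delta^2).$$

Let $\mathcal M$ be the stochastic integral with $n=0$. We have shown that
$$\Big\|S_\delta-\sum_{n=1}^{N(\beta)}e_n-\mathcal M\Big\|_2=o(v_\delta).\tag{C.6}$$

*Step 4: The bracket.* Put $c_t=e^{-\beta^2C_{t,T}(\theta_0,\theta_0)/2}$. By (C.1), $c_t\lesssim\min(1,\delta/r_t)^{2-\kappa}$ for $t\ge0$. The bracket of $\mathcal M$ is
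$$\langle\mathcal M\rangle=\beta^2\int_0^Tc_t^2\iint\dot C_t(\theta_0,\theta_y)\,\chi(x)\chi(x+y)\sin\beta\varphi_t(\theta_x)\,\sin\beta\varphi_t(\theta_{x+y})\,dx\,dy\,dt.$$
The $\mathbb P_0$-expectation of this expression is
$$\operatorname{Var}_0S_\delta(\varphi_T)-\operatorname{Var}_0O_0^{(0)}(\varphi_0)=v_\delta^2+O(\delta^{4-2\kappa}).$$
Write the product of sines as a difference of cosines and apply Lemma C.2. This gives
$$\big\|\langle\mathcal M\rangle-\mathbb E_0\langle\mathcal M\rangle\big\|_2\lesssim\int_0^1\min(1,\delta/r)^{4-2\kappa}\,r^2\,(\delta+r)^{\kappa/2}\,\frac{dr}r.$$
The right-hand side is $o(\delta^2)$ if $\kappa<1$, and $O(\delta^2)$ if $\kappa=1$. In both cases, $\langle\mathcal M\rangle/v_\delta^2\to1$ in $L^2$.

Hence $\mathcal M/v_\delta$ is bounded in $L^2$. By the Dambis–Dubins–Schwarz theorem, it converges in law to $\mathcal N(0,1)$ along any admissible choice of $T$ and $\operatorname{supp}z$.

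*Step 5: Removing the cutoffs.* Let $z$ be general and fix $\delta$. Compute the constants $e_n$ for the coupling $z\mathbf 1_{B(0,L)}$. They are bounded, so they converge along subsequences as $T\to\infty$ and then $L\to\infty$. For $n\ge2$, call the limits $m_n(\delta)$. By Step 2, the limit of $e_1$ is $m_1(\delta)+O(\delta^{2-\kappa})$. Replacing $z$ by $wz$ replaces $e_n$ by $w^ne_n$.

The variable $S_\delta$ is bounded, and its moments are integrals of the characteristic functional. By Theorem 2.1, its moments and its law therefore converge to those under $\mu_{wz}$. For each $\delta$, choose $L$ and $T$ far enough along the subsequences. The theorem then follows from (C.6) and Step 4. ∎

## Appendix D. Proofs of Theorem 4.1 and Corollary 4.2

*Proof of Theorem 4.1.* By Lemma C.1, $\chi*k_\delta/a_\delta\to\chi$ in $L^1$. Since $z$ is bounded, $m_1(\delta)/a_\delta\to\int\chi z$. For $n\ge2$ we have $m_n(\delta)/a_\delta\to0$. By Theorem 3.1 with $w=1$ and (3.3),
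$$\mathbb E_{\mu_z}\Big|\frac{S_\delta-\sum_nm_n(\delta)}{a_\delta}\Big|^2\lesssim\frac{v_\delta^2}{a_\delta^2}\lesssim\frac1{\log(1/\delta)}.$$
This tends to zero and is summable along $\delta_k=e^{-k^2}$, which proves (i).

For (ii), choose $\chi\in C_c(U)$ with $\int\chi z\ne\int\chi z'$. For small $\delta$, the statistic $S_\delta$ depends only on $\varphi|_U$. The normalization $a_\delta$ does not depend on the coupling function. The event
$$\Big\{\lim_{k\to\infty}S_{\delta_k}/a_{\delta_k}=\int\chi z\Big\}$$
is thus determined by $\varphi|_U$. It has probability one under $\mu_z$ and probability zero under $\mu_{z'}$. ∎

*Proof of Corollary 4.2.* We have $|m_1(\delta)|\asymp a_\delta$. The odd polynomials $P_\delta(u)=\sum_nu^nm_n(\delta)/m_1(\delta)$ therefore converge to the identity in $C^1$ on compact sets. Since $S_\delta/m_1(\delta)\to w$ in probability, it follows that $\hat w_\delta\to w$ in probability. By the mean value theorem,
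$$\frac{S_\delta}{m_1(\delta)}-P_\delta(w)=P_\delta(\hat w_\delta)-P_\delta(w)=(1+o_{\mathbb P}(1))\,(\hat w_\delta-w).$$
Multiplying by $m_1(\delta)/v_\delta$ and applying (3.4) completes the proof. ∎
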